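\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,enumitem,amsmath,amssymb,amsthm,mathtools,tikz,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\conn}{\psi_{\mathsf{conn}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dl}{dl}

\title{The Perceptron Order of Connectedness:\\ Almost Linear, but Not Linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{order} of a predicate on black-and-white images is the least degree of a real polynomial in the pixels whose sign decides the predicate.
In \emph{Perceptrons} (1969), Minsky and Papert showed that connectedness has order $\Omega(\sqrt N)$ on a square retina with $N$ pixels. They asked for the true order and suspected that it is at least $N/2$. We prove the following.
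\begin{itemize}
\item The order of connectedness is $\Omega(N/\log^2N)$, so the correct exponent is $1$.
\item The order of connectedness is $o(N)$. Thus the suspected bound fails, and so does every other linear bound.
\item The lower bound holds for every topologically invariant predicate that is not a function of the Euler number on non-empty images.
\end{itemize}
We also improve the quantum query lower bound for connectivity in the undirected $n\times n$ grid from $\Omega(n^{2-\varepsilon})$, due to Ambainis et al.~[MFCS 2020], to $\Omega(n^2/\log^2n)$.

The lower bounds come from a planar network for parity that can be substituted into itself. For the upper bound, we pass to translation-invariant random images and cut the plane into strips, on which connectivity is unable to count.
\end{abstract}

\section{Introduction}

A real polynomial $p$ \emph{sign-represents} a function $f\colon\{0,1\}^m\to\{0,1\}$ if $p(x)>0$ whenever $f(x)=1$, and $p(x)<0$ whenever $f(x)=0$. The least degree of such a polynomial is the \emph{order} of $f$, today mostly called its \emph{threshold degree}. Minsky and Papert~\cite{MP} used this measure to describe the limits of perceptrons. It has since become a basic tool in learning theory and circuit complexity; see, e.g.,~\cite{KS,SW}.

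\subsection{The Order of Connectedness}

A \emph{figure} is a finite set $X\subseteq\ZZ^2$ of black pixels, and a \emph{predicate} $\psi$ maps figures to $\{0,1\}$. Restricting $\psi$ to subsets of the \emph{retina} $\{1,\dots,n\}^2$ gives a Boolean function of $N=n^2$ variables, whose order we denote by $\ord_n(\psi)$.

The central example in~\cite{MP} is the predicate $\conn$, which holds if any two black pixels are joined by a black path with horizontal and vertical steps. Chapter~5 of that book establishes three results.
\begin{enumerate}
\item In the plane, $\ord_n(\conn)=\Omega(\sqrt N)$.
\item On a long torus of constant width, the order of connectedness is linear in the number of pixels.
\item Topologically invariant predicates of bounded order are essentially functions of the \emph{Euler number}, which is the number of components minus the number of holes.
\end{enumerate}
In the same chapter, Minsky and Papert ask for the true order of connectedness as a function of $N$, and they state the suspicion that it is at least $N/2$. To our knowledge, their bound $\Omega(\sqrt N)$ for the plane has not been improved, and no sublinear upper bound was known.

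\subsection{The Known Technique: Drawing Switching Networks}

Parity on $k$ variables has order $k$. It therefore suffices to draw a switching network for parity as a figure in which every pixel is a constant or a literal. The usual network has two wires that each variable either exchanges or leaves alone. These wires cross, and the crossing-free replacement in~\cite{MP} has area quadratic in $k$.

Some loss is to be expected. Planar networks on a cylinder of constant width can count modulo a constant, by rotating their wires; compare~\cite{Hansen}. On a rectangle of constant width, however, connectivity lies in $\mathsf{AC}^0$~\cite{BLMS}. A cylinder can of course be flattened into nested rings, but $k$ nested rings again occupy area $\Omega(k^2)$.

\subsection{Our Approach: Rings and Strips}

\paragraph{Rings Can Be Nested Recursively.}
We use networks with four terminals, which are paired either as $\{1,2\},\{3,4\}$ or as $\{2,3\},\{4,1\}$. A quarter turn exchanges these two pairings. Conversely, four copies of such a network form a ring that performs a quarter turn or does nothing, depending on their state. Hence the construction can be substituted into itself. Each substitution almost squares the area and loses only a factor of about $4$ in the number of variables per pixel. After about $\log_2\log N$ rounds, the total loss is $O(\log^2N)$.

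\paragraph{Most of the Plane Consists of Strips.}
For the upper bound, we show that connectedness has decision lists of width $o(N)$. A compactness argument reduces this task to random colorings of the infinite plane with a translation-invariant law. In such a coloring, we fix a set of pixels of small density that confines the remaining infinite black-white interfaces to strips, with boundedly many interfaces in each. The connections inside a strip are given by a product of non-crossing matchings. Such matchings cannot permute their strands, and this lets us determine the product by fixing only a small fraction of its factors.

\subsection{Our Results}

\paragraph{Connectedness.}
Our two main theorems show that the order is $N^{1-o(1)}$ and nevertheless sublinear. In particular, the suspected bound $N/2$ is false on all large square retinas.

\begin{theorem}\label{thm:lower}
We have $\ord_n(\conn)=\Omega(n^2/\log^2n)$.
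\end{theorem}

\begin{theorem}\label{thm:upper}
We have $\ord_n(\conn)=o(n^2)$.
\end{theorem}

The proof of Theorem~\ref{thm:upper} gives no explicit rate, and we do not determine the growth within the remaining factor of $\log^2n$.

\paragraph{Topological Predicates.}
The lower bound extends to a gap theorem; see Section~\ref{sec:figures} for the definitions.

\begin{theorem}\label{thm:topological}
Let $\psi$ be a topological predicate. If the value of $\psi$ on non-empty regular figures is not a function of the Euler number, then $\ord_n(\psi)=\Omega(n^2/\log^2n)$.
\end{theorem}

The hypothesis cannot be dropped, since the Euler number of a regular figure is a polynomial of degree $4$ in the pixels~\cite{MP}.

\paragraph{Paths in Grids.}
Let $\textsc{Path}_n$ have one variable for each edge of the undirected grid on $\{0,\dots,n\}^2$, and let it accept if the present edges contain a path from $(0,0)$ to $(n,n)$.

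\begin{theorem}\label{thm:path}
The order of $\textsc{Path}_n$ is $\Omega(n^2/\log^2n)$ and $o(n^2)$. Its bounded-error quantum query complexity is $\Omega(n^2/\log^2n)$.
\end{theorem}

\subsection{Related Results}

The closest result we know is due to Ambainis et al.~\cite{Amb}, who show that $\textsc{Path}_n$ needs $\Omega(n^{2-\varepsilon})$ quantum queries for every $\varepsilon>0$. They also use a recursively composed function, which they embed through Dyck words. Their argument is an adversary bound and does not give a bound on the order.

Lemma~\ref{lem:product} is a decision-list version of a known phenomenon: products in aperiodic monoids are easy, for bounded-depth circuits~\cite{BLMS} as well as for quantum queries~\cite{AGS}. The strip structure of stationary planar colorings goes back to Burton and Keane~\cite{BK91}, and Lemma~\ref{lem:two} is proved by a variant of their trifurcation count~\cite{BK89}. Lemma~\ref{lem:fence} is close in spirit to Tim\'ar's theorem on one-ended spanning trees~\cite{Timar}. We prove all three lemmas directly.

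\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects definitions and the two general tools that bound the order from below and from above. Section~\ref{sec:lower} constructs the parity networks and derives the lower bounds. Section~\ref{sec:upper} proves the upper bounds and can be read independently of Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

All curves are polygonal, and we use the Jordan--Schoenflies theorem for such curves without further mention. A \emph{proper curve} is a simple curve that tends to infinity in both directions.

\subsection{Figures}\label{sec:figures}

A figure $X$ is \emph{regular} if no $2\times2$ block is colored like a checkerboard. The unit squares centered at the pixels of $X$ then form a compact surface with boundary. The components of this surface and of its complement are the vertices of a tree $T(X)$, in which two components are adjacent if they share a boundary curve. We root $T(X)$ at the unbounded component. Every finite rooted tree arises in this way. The Euler number is the number of vertices of odd depth minus the number of vertices of positive even depth.

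A predicate is \emph{topological} if its value on a regular figure $X$ depends only on the isomorphism type of the rooted tree $T(X)$. This includes every predicate that is invariant under homeomorphisms of the plane.

\subsection{Projections}

A \emph{projection} of $f$ is obtained by replacing each variable by a constant or a literal. The same literal may be used several times.

\begin{fact}[\cite{MP}]\label{fact:parity}
If parity on $k$ variables, or its negation, is a projection of $f$, then $f$ has order at least $k$.
\end{fact}

\begin{proof}
Substituting constants and literals does not increase the degree. If $p$ sign-represents parity or its negation, then all terms of $\sum_{z\in\{0,1\}^k}(-1)^{z_1+\dots+z_k}p(z)$ have the same sign. But this sum vanishes for every monomial that misses a variable.
\end{proof}

\subsection{Decision Lists}

We need the width of decision lists~\cite{Rivest} for arbitrary finite alphabets and outputs, in the following form. For a set $D$ of strings of a common length, a string $y$ and a set $J$ of positions, let $D[y,J]$ consist of the strings in $D$ that agree with $y$ on $J$.

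\begin{definition}
Let $g$ be a function on a finite set $\Sigma$ of strings of a common length. Its \emph{width} $\dl(g)$ is the least $w$ such that, for every non-empty $D\subseteq\Sigma$, there are $y\in D$ and a set $J$ of at most $w$ positions for which $g$ is constant on $D[y,J]$.
\end{definition}

We refer to the passage from $D$ to $D[y,J]$, where $y\in D$, as \emph{fixing} the positions in $J$. The resulting set is non-empty, and several successive fixings amount to a single one.

\begin{lemma}\label{lem:dl}
Width has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It does not increase when the domain is restricted.
\item If $g$ is determined by $g_1,\dots,g_k$, then $\dl(g)\le\sum_i\dl(g_i)$.
\item If each position of the string $h(y)$ is determined by a fixed set of at most $m$ positions of $y$, then $\dl(g\circ h)\le m\cdot\dl(g)$.
\item If every $x\in\Sigma$ has a set $Z$ of positions with $|Z|+\dl(g|_{\Sigma[x,Z]})\le w$, then $\dl(g)\le w$.
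\item The order of a Boolean function is at most its width.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), make $g_1,\dots,g_k$ constant one after another. For (c), apply the definition to $h(D)$, pick a preimage in $D$ of the resulting string, and fix the positions that determine the resulting set $J$. For (d), pick any $x\in D$, fix its set $Z$, and continue in $D[x,Z]$.

For (e), we show by induction on $|D|$ that $g$ is sign-represented on $D$ by a polynomial of degree at most $\dl(g)$. Choose $y,J$ as in the definition, and take such a polynomial for $D\setminus D[y,J]$. The indicator of agreeing with $y$ on $J$ has degree $|J|$. Adding a large positive or negative multiple of it gives the correct sign on $D[y,J]$ and changes nothing on the rest of $D$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

A \emph{network} is a subgraph $G$ of the square grid in which each edge is labeled by $1$ or by a literal. For an assignment $z$, the graph $G(z)$ has all vertices of $G$ and those edges whose labels evaluate to $1$. A \emph{wire} is a path with all labels equal to $1$. Wires are vertex-disjoint from each other and from the rest of the network, except where we join them explicitly. We give sizes of rectangles as width times height.

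\begin{definition}
A \emph{switch} for a Boolean function $f$ is a network $G$ in a rectangle, with four distinct \emph{terminals} $1,2,3,4$ from top to bottom on the right side, such that $G(z)$ is a forest with exactly two components for every $z$. These components must partition the terminals as
\[
\{1,2\},\{3,4\}\quad\text{if }f(z)=0,\qquad\qquad \{2,3\},\{4,1\}\quad\text{if }f(z)=1.
\]
\end{definition}

The two edges $12$ and $34$ form a switch for the constant $0$. For a single variable $z_1$, take the boundary cycle of a $1\times3$ rectangle. Label the edges $12$ and $34$ by $\neg z_1$, label the edge $23$ and one edge of the left side by $z_1$, and label all other edges by $1$. The rectangle of a switch can always be enlarged by empty space.

\subsection{Composing Switches}

We first turn a switch into a device that rotates four wires. Indices are taken modulo~$4$.

\begin{lemma}\label{lem:rotor}
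Suppose that $f$ has a switch of size $s\times s$. Then there is a network of size $(s+O(1))\times(4s+O(1))$, called a \emph{rotor}, with the following properties. It has inputs $a_1,\dots,a_4$ on the left side and outputs $b_1,\dots,b_4$ on the right side, both ordered from top to bottom, as well as one port on the top side and one on the bottom side. Once the two ports are joined by an external wire, every assignment $z$ yields a forest with four components, the $i$-th of which contains $a_i$ and $b_{i+f(z)}$.
\end{lemma}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=1.4,yscale=0.95]
\foreach \i/\y in {1/4.2,2/2.8,3/1.4,4/0}{
  \draw[fill=gray!15] (0,\y) rectangle (1.6,\y+1);
  \node at (0.8,\y+0.5) {$G_{\i}$};
  \foreach \h in {0.2,0.4,0.6,0.8}{\node[circle,fill,inner sep=1pt] at (1.6,\y+\h) {};}
  \draw[thick] (-0.5,\y+1.2) node[left] {$a_{\i}$} -- (1.85,\y+1.2) -- (1.85,\y+0.8) -- (1.6,\y+0.8);
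  \draw[thick] (1.6,\y+0.6) -- (2.9,\y+0.6) node[right] {$b_{\i}$};
  \draw[thick] (2.3,\y+0.6) -- (2.3,\y+1.6);
  \draw[thick] (1.6,\y+0.2) -- (2.3,\y+0.2);
}
\node[above] at (2.3,5.8) {top port};
\draw[thick] (2.3,0.2) -- (2.3,-0.3) node[below] {bottom port};
\end{tikzpicture}
\caption{A rotor. The dots are the terminals $1,2,3,4$ of four identical switches.}
\label{fig:rotor}
\end{figure}

\begin{proof}
Stack four copies $G_1,\dots,G_4$ of the switch, all on the same variables, with a free row above each; see Figure~\ref{fig:rotor}. Lead a wire from $a_i$ over the top of $G_i$ to its terminal $1$. For $i=2,3,4$, join terminal $4$ of $G_{i-1}$ and terminal $2$ of $G_i$ to $b_i$. Join terminal $2$ of $G_1$ to $b_1$ and to the top port, and join terminal $4$ of $G_4$ to the bottom port. This takes three extra columns.

After the ports are joined, the wires attached to $b_i$ form a tree $B_i$, and terminals $2$ and $4$ of $G_i$ are attached to $B_i$ and $B_{i+1}$, respectively. Each of the two trees of $G_i(z)$ contains exactly one of the terminals $2$ and $4$. So the result is a forest with one component for each $B_i$. The tree that contains terminal $1$ is attached to $B_i$ if $f(z)=0$, and to $B_{i+1}$ otherwise.
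\end{proof}

The next lemma adds a whole row of rotors to a switch. The space used for wiring does not depend on $s$.

\begin{lemma}\label{lem:row}
There is a constant $C$ with the following property. Suppose that $g$ has a switch of size $W\times H$, and that $f_1,\dots,f_t$ have switches of size $s\times s$, where $t\ge1$. Then $g\oplus f_1\oplus\dots\oplus f_t$ has a switch of size
\[
(\max\{W,ts\}+Ct)\times(H+4s+Ct).
\]
\end{lemma}

\begin{proof}
Place rotors for $f_1,\dots,f_t$ from left to right, and join the outputs of each rotor to the inputs of the next one in order. Four wires in the same order need only $O(1)$ columns to change their heights. From the top port of the $j$-th rotor, lead a wire $j$ rows up and then to the left end of the row. From its bottom port, lead a wire $j$ rows down and then to the left end. These wires are nested. We obtain a rectangle $A$ of size $(ts+O(t))\times(4s+O(t))$. From top to bottom, its left side shows
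\begin{equation}\label{eq:order}
\text{upper ends }t,\dots,1,\qquad a_1,\dots,a_4,\qquad\text{lower ends }1,\dots,t.
\end{equation}

Next, surround the switch for $g$ by $t$ nested wires, numbered from the inside. Each starts on the right side above the switch, passes around its left side, and returns to the right side below it. This gives a rectangle $B$ of size $(W+t)\times(H+2t)$. Its right side shows the sequence~\eqref{eq:order}, with the terminals in place of $a_1,\dots,a_4$.

Rotate $B$ by $180$ degrees and place it below $A$, with the left sides aligned. The $2t+4$ ends of $B$ now lie on the left side in reverse order. We can thus join them to the corresponding ends of $A$ by nested U-shaped wires, using $2t+4$ extra columns. Finally, extend the outputs of the last rotor to the right side of the bounding rectangle and declare them to be the terminals.

The two ports of each rotor are now joined by a wire. By Lemma~\ref{lem:rotor}, attaching the $j$-th rotor preserves the property of being a forest with two components, and it shifts the terminal indices by $f_j(z)$. A shift by one exchanges the two partitions in the definition of a switch.
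\end{proof}

\subsection{A Small Switch for Parity}

Let $k(n)$ be the largest $k$ such that parity on $k$ variables has a switch of size $n\times n$. Note that $k(n)\ge1$ for $n\ge3$.

\begin{theorem}\label{thm:switch}
We have $k(n)=\Omega(n^2/\log^2n)$.
\end{theorem}

\begin{proof}
Start with the switch for the constant $0$ and apply Lemma~\ref{lem:row} $r$ times with $t=4r$. For each of the $4r^2$ functions involved, use parity on a fresh set of $k(s)$ variables. Both sides of the resulting rectangle are at most $4rs+C'r^2$, for an absolute constant $C'$. Hence
\begin{equation}\label{eq:rec}
k(4rs+C'r^2)\ge4r^2\,k(s).
\end{equation}
For large $n$, choose $r=\lfloor\sqrt n/\log n\rfloor$ and $s=\lfloor(n-C'r^2)/(4r)\rfloor$. Then $\sqrt n\le s\le\sqrt n\log n\le n^{2/3}$ and $4rs/n=1-O(1/\log^2n)$. Writing $\gamma(n)\coloneqq k(n)\log^2n/n^2$, we obtain from~\eqref{eq:rec} that
\[
\gamma(n)\ge\gamma(s)\left(\frac{4rs}{n}\right)^2\left(\frac{\log n}{2\log s}\right)^2
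\ge\gamma(s)\left(1-O\Big(\frac{\log\log n}{\log n}\Big)\right)
\ge\gamma(s)\,e^{-1/\sqrt{\log n}}
\]
for all $n$ above some constant $n_0\ge9$. Iterate this inequality until the argument lies between $3$ and $n_0$, where $\gamma$ has a positive minimum. In each step, the logarithm of the argument shrinks by a factor of at least $3/2$. So the exponents $1/\sqrt{\log n}$ have a bounded sum, and $\gamma$ is bounded away from zero.
\end{proof}

The \emph{picture} of $G(z)$ is the figure with a black pixel $2v$ for each vertex $v$ and a black pixel $u+v$ for each edge $uv$ of $G(z)$. Every pixel of the picture is a constant or a literal in $z$. The picture is a regular figure, and it is a thickening of the plane graph $G(z)$.

\begin{corollary}[Theorem~\ref{thm:lower} and the lower bounds of Theorem~\ref{thm:path}]\label{cor:lower}
Both $\conn$ on the $n\times n$ retina and $\textsc{Path}_n$ have order $\Omega(n^2/\log^2n)$, and both require $\Omega(n^2/\log^2n)$ quantum queries.
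\end{corollary}

\begin{proof}
Take a switch for parity of side length $\lfloor n/2\rfloor-2$, and join its terminals $2$ and $3$ by a wire in the next column. The picture of this network fits into the retina, and it is connected exactly if the parity is even.

For $\textsc{Path}_n$, place a switch for parity in the square $[1,n-2]^2$. Lead a wire from terminal $1$ to the right and up to $(n,n)$. Lead another one from terminal $2$ to the right, down, and along the bottom to $(0,0)$. The two corners are connected exactly if the parity is even.

The bounds on the order follow from Fact~\ref{fact:parity} and Theorem~\ref{thm:switch}. The quantum bounds follow since parity on $k$ variables needs at least $k/2$ queries with bounded error~\cite{BBCMW}.
\end{proof}

\subsection{Topological Predicates}

A \emph{move} on a rooted tree picks an edge and attaches one new leaf to each of its two endpoints. Two trees are \emph{equivalent} if they are related by a sequence of moves and inverse moves. Moves preserve the Euler number. The following converse is a version of the cancellation of holes against components in~\cite[Chapter~5]{MP}.

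\begin{lemma}\label{lem:moves}
Any two rooted trees with at least one edge and the same Euler number are equivalent.
\end{lemma}

\begin{proof}
Let $\ell$ be a non-root leaf attached to $u$, and let $u,u',u''$ be a path that avoids $\ell$. Apply a move at $u'u''$, and then remove $\ell$ and the new leaf at $u'$ by an inverse move at $uu'$. This relocates $\ell$ from $u$ to $u''$.

In this way, we lift leaves of depth at least $3$ by two levels until the tree has depth at most $2$. Then we relocate all leaves of depth $2$ to a single child $b$ of the root. Inverse moves at the edge between $b$ and the root now cancel children of $b$ against other children of the root. We end with one of two trees: a root with $j\ge1$ leaves, of Euler number $j$, or a root whose only child has $j\ge1$ leaves, of Euler number $1-j$. The Euler number thus determines the final tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:topological}]
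By Lemma~\ref{lem:moves}, there are trees $T,T'$ on which $\psi$ differs and such that $T'$ arises from $T$ by one move. Fix a regular figure $X$ with $T(X)=T$. The edge of the move joins a black component $B$ to a white component $W$. Along their common closed boundary curve, some pixel of $W$ has its right neighbor in $B$.

Magnify $X$ by the factor $2s+5$, so that this pixel becomes a white square. Inside the square, with a margin of two pixels, draw the picture of a switch of size $s\times s$ for parity on $k(s)$ variables. Join terminals $1$ and $2$ to $B$ by horizontal black bars. The resulting figure $X(z)$ is regular.

If the parity of $z$ is odd, then each of the two trees of the switch is attached to $B$ exactly once, and $T(X(z))=T$. If it is even, then the tree containing terminals $1$ and $2$ is attached twice and cuts off a new hole of $B$ inside the square. The other tree is a new component without holes. It lies in $W$ and not in the new hole, since terminal $3$ touches the margin below both bars. So $T(X(z))=T'$.

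Hence parity on $k(s)$ variables, or its negation, is a projection of $\psi$ on a retina of side length $O(s)$, where the constant depends only on $X$. Fact~\ref{fact:parity} and Theorem~\ref{thm:switch} finish the proof.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

In this section, we work with the triangulation of the plane that has vertex set $\ZZ^2$ and edges in the directions $(1,0)$, $(0,1)$ and $(1,1)$. Let $x$ color the vertices black and white. In every triangle that has both colors, join the midpoints of the two bichromatic edges by a segment. These segments form a locally finite family of disjoint simple curves, the \emph{interfaces} of $x$. Closed interfaces are called \emph{loops}. All others are proper curves and are called \emph{lines}. We orient interfaces so that black is on their left.

Let $Q_L\coloneqq[0,L]^2$, and let $\Sigma_L$ be the set of colorings of its vertices. The \emph{pattern} $\pi_L(x)$ consists of the colors on $\partial Q_L$, together with the matching of the bichromatic edges of $\partial Q_L$ that is given by the interface arcs inside $Q_L$. Two boundary vertices are joined by a monochromatic path in $Q_L$ if and only if none of these arcs separates them. So the pattern determines all such connections. Our goal is the following theorem.

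\begin{theorem}\label{thm:pattern}
We have $\dl(\pi_L)=o(L^2)$.
\end{theorem}

\subsection{Products of Non-Crossing Matchings}

An \emph{$(a,b)$-diagram} is a non-crossing perfect matching of $a$ points on the left side and $b$ points on the right side of a rectangle. Diagrams are multiplied by placing them side by side and discarding closed curves. The \emph{rank} of a diagram is the number of pairs that join the two sides. We use two elementary properties. First, if $a,b\le\rho$, then the only $(a,b)$-diagram of rank $\rho$ is the identity on $\rho$ points. Second, an $(a,b)$-diagram of rank $r$ is the product of an $(a,r)$-diagram and an $(r,b)$-diagram.

\begin{lemma}\label{lem:product}
For all $\rho\ge0$ and $\varepsilon>0$, there is a constant $C(\rho,\varepsilon)$ such that the following holds. Let $a_0,\dots,a_t\le\rho$, and consider strings $(d_1,\dots,d_t)$ in which $d_i$ is an $(a_{i-1},a_i)$-diagram. Then the function that maps such a string to the product $d_1\cdots d_t$ has width at most $\varepsilon t+C(\rho,\varepsilon)$.
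\end{lemma}

\begin{proof}
We use induction on $\rho$. For $\rho=0$ the product is constant. Let $\rho\ge1$ and $M\coloneqq\lceil2/\varepsilon\rceil$, and let $D$ be a non-empty set of strings.

Scan the positions from left to right. If all remaining strings have rank $\rho$ at the current position $i$, then they all have the identity there, and we proceed to $i+1$. Otherwise, we fix $d_i$ to a value of rank less than $\rho$ and jump to position $i+M$. Let $i_1<\dots<i_k$ be the fixed positions. If $k=0$, the product is constant on $D$. Otherwise $k-1\le t/M$, and we also fix the at most $M-1$ positions skipped after $i_k$.

Factor $d_{i_j}=b_jc_j$ through $r_j<\rho$ points, and put
\[
d_j'\coloneqq c_j\,d_{i_j+1}\cdots d_{i_{j+1}-1}\,b_{j+1}\qquad(1\le j<k).
\]
On the remaining strings, $d_j'$ is an $(r_j,r_{j+1})$-diagram that is determined by the $M-1$ positions skipped after $i_j$. The full product is determined by $d_1'\cdots d_{k-1}'$. By induction and Lemma~\ref{lem:dl}(c), it can be made constant by fixing at most $M\bigl(\tfrac\varepsilon2(k-1)+C(\rho-1,\tfrac\varepsilon2)\bigr)$ further positions. In total, we have fixed at most
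\[
\frac tM+M+\frac{\varepsilon t}2+M\,C(\rho-1,\tfrac\varepsilon2)\le\varepsilon t+M+M\,C(\rho-1,\tfrac\varepsilon2)
\]
positions.
\end{proof}

\subsection{Cutting Stationary Colorings into Strips}

A random object is \emph{stationary} if its law is invariant under translations by $\ZZ^2$. Throughout this subsection, $x$ is an arbitrary stationary coloring of $\ZZ^2$. All further objects are built from $x$ and from independent random choices by rules that commute with translations, so they are jointly stationary with $x$. Statements about them are meant almost surely.

The \emph{density} of a stationary set of vertices is the probability that it contains the origin. For a subset $A$ of the plane, let $[A]$ be the set of vertices of all closed triangles that meet $A$. The \emph{cost} of a stationary set $A$ is the density of $[A]$.

We need two standard consequences of the mass-transport principle; see~\cite{BLPS} for background.

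\begin{fact}\label{fact:mt}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item If every triangle points to at most two triangles, in a stationary way, then only finitely many triangles point to any given triangle.
\item On each line, the set of crossed edges that belong to a given stationary edge set is either empty or unbounded in both directions.
\end{enumerate}
\end{fact}

\begin{proof}
By stationarity, the expected number of pointers that enter the two triangles of a unit square equals the expected number that leave them. This proves (a). If the set in (b) had a first or a last element on some line, then all triangles along that line could point to the triangle following this element, contrary to (a).
\end{proof}

A \emph{region} is a component of the plane after all lines have been removed. Loops are not removed.

\begin{lemma}\label{lem:two}
Every region is bounded by at most two lines.
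\end{lemma}

\begin{proof}
A \emph{tripod} consists of three arcs from a common point that end on three distinct lines, and that otherwise avoid each other and all lines. A region with three boundary lines contains a tripod. So if the lemma fails, there are $k$ and $c>0$ such that the interior of $Q_k$ contains a tripod with probability $c$.

Divide $Q_{mk}$ into $m^2$ squares of side length $k$, and choose a tripod in the interior of each square that has one. The number $T$ of chosen tripods has expectation $cm^2$. At most $4mk$ lines meet $Q_{mk}$, since each of them crosses its boundary. Contracting a suitable compact arc of each such line gives a simple bipartite planar graph with $3T$ edges and at most $T+4mk$ vertices. Hence $3T\le2(T+4mk)$, that is, $T\le8mk$. This is a contradiction for large $m$.
\end{proof}

Every line separates the plane, so the regions and lines are the vertices and edges of a tree. By Lemma~\ref{lem:two}, this tree is a finite or infinite path. Thus the lines are arranged side by side and indexed by an interval of $\ZZ$. We call a region bounded by exactly one line an \emph{end region}. Such a region contains a proper curve of small cost.

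\begin{lemma}\label{lem:fence}
For every $\delta>0$, there is a stationary choice of one proper curve inside each end region such that the union of these curves has cost at most $\delta$.
\end{lemma}

\begin{proof}
Mark every edge of the triangulation independently with probability $p>0$. Let $R$ be an end region with boundary line $\sigma$. Let $(e_t)_{t\in\ZZ}$ be the edges crossed by $\sigma$, in order; the choice of the index $0$ will not matter. Let $v_t$ be the endpoint of $e_t$ in $R$, and let $\tau_t$ be the triangle that contains $e_t$ and $e_{t+1}$.

For each triangle $\tau$ with a vertex in $R$, let $h(\tau)$ be the least $t$ that minimizes the distance between the centroids of $\tau$ and $\tau_t$. Then $h(\tau_t)=t$. There are at most two end regions, so $h$ has finite fibers by Fact~\ref{fact:mt}(a). Let $\Gamma$ be the graph formed by
\begin{itemize}
\item the vertices $v_t$ for which $e_t$ is marked, and
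\item the edges inside $R$ whose two triangles $\tau,\tau'$ satisfy $h(\tau)<t\le h(\tau')$ for some marked $e_t$.
\end{itemize}

\begin{claim}
If $e_s$ and $e_t$ are marked, then $v_s$ and $v_t$ lie in the same component of $\Gamma$.
\end{claim}
\begin{proof}
Let $s<t$, and let $U$ be the finite set of triangles with $s\le h(\tau)<t$. The edges that belong to exactly one triangle of $U$ form a finite graph in which all degrees are even. An edge with exactly one endpoint in $R$ is some $e_j$, and it belongs to this graph only for $j=s$ and $j=t$. The edges of this graph with both endpoints in $R$ belong to $\Gamma$. Unless $v_s=v_t$, they form a finite graph whose vertices of odd degree are exactly $v_s$ and $v_t$. These two vertices are therefore connected.
\end{proof}

The component $\Gamma_0$ given by the claim is unbounded. Take a thin polygonal regular neighborhood of $\Gamma_0$ inside $R$, of a fixed thickness. Since it is connected, exactly one of its boundary curves separates $\Gamma_0$ from $\sigma$. This curve is not closed, because both $\Gamma_0$ and $\sigma$ are unbounded. So it is a proper curve, and we choose it.

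Given $x$, an edge inside $R$ belongs to $\Gamma$ with probability at most $\min\{1,\,p\,|h(\tau)-h(\tau')|\}$, and a vertex is an endpoint of a marked edge with probability at most $6p$. By dominated convergence, the density of the vertices of the graphs $\Gamma$ tends to $0$ as $p\to0$. The chosen curves stay within distance $1$ of these graphs, so their cost tends to $0$ as well.
\end{proof}

We can now describe the decomposition. A \emph{strip} $S$ is the closed set between two disjoint proper curves, its \emph{fences}. We require that each fence is a line or is disjoint from all lines, that the interior of $S$ contains a finite number $\rho(S)\ge1$ of lines, and that each of these separates the two fences. We call them the \emph{lines of $S$}.

A \emph{cut} is an arc in $S$ from one fence to the other that meets the fences only at its ends and meets each line of $S$ exactly once, crossing it at the midpoint of an edge. Consider a locally finite family of disjoint cuts that is unbounded in both directions along a line of $S$. It divides $S$ into closed discs with disjoint interiors, indexed by $\ZZ$, which we call \emph{pieces}. Each piece is bounded by two consecutive cuts and two arcs of fences, and each line of $S$ traverses it in a single arc from one cut to the other.

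Given a set $Z$ of vertices, an interface $\lambda$ is \emph{frozen} if $[\lambda]\subseteq Z$. In this case, $\lambda$ is also an interface of every coloring that agrees with $x$ on $Z$.

\begin{lemma}\label{lem:strips}
For every $\varepsilon>0$, there are integers $K,w\ge1$, a stationary set $Z$ of density at most $\varepsilon$, and a stationary family of strips with disjoint interiors, each divided into pieces, such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item Every line is frozen or is a line of one of the strips.
\item Every strip $S$ satisfies $\rho(S)\le K$.
\item If $P$ is a piece of $S$, then $[\partial P]\subseteq Z$, and every interface that meets $\partial P$ and is not a line of $S$ is frozen.
\item Every piece contains at most $w$ vertices outside $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta>0$ be small; we specify it below in terms of $\varepsilon$ and the law of $x$.

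\emph{Fences.} Take as fences the curves from Lemma~\ref{lem:fence}, together with each line independently with probability $\delta$. Since a vertex lies in six triangles, the fences have cost at most $7\delta$. On either side of any line, there is an end region or there are infinitely many further lines. In both cases, we reach a fence after passing finitely many lines. Hence every line that is not a fence is a line of a strip bounded by two consecutive fences. In each such strip $S$, choose one of its lines $\sigma_S$ uniformly at random.

\emph{Cuts.} An edge crossed by $\sigma_S$ is \emph{short} if its midpoint lies on a cut of diameter less than $K$. For each short edge we select such a cut, say the first one in a fixed enumeration of the polygonal arcs with rational corners, written relative to that midpoint. Call $S$ \emph{good} if $\rho(S)\le K$ and $S$ has a short edge. Every strip has a cut and is therefore good for all large $K$. So we can choose $K$ such that the vertices in strips that are not good have density at most $\varepsilon/4$.

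Mark all edges afresh and independently with probability $q\in(0,1)$. In a good strip, keep the cut of a short edge if this edge is marked and no other marked edge has its midpoint within distance $2K$ of the midpoint of this edge. The kept cuts are disjoint and locally finite. By Fact~\ref{fact:mt}(b), a good strip has infinitely many short edges. Among them are infinitely many that are far apart, and their cuts are kept independently with probability bounded away from zero. So some cut is kept. By Fact~\ref{fact:mt}(b) again, the kept cuts are unbounded in both directions along $\sigma_S$, and they divide $S$ into pieces. Their cost is $O(qK^2)$, which is at most $\delta$ for small $q$.

Since pieces are bounded, we can now choose $w$ such that the vertices in pieces with more than $w$ vertices have density at most $\varepsilon/4$.

\emph{Loops.} Let $F$ be the union of all fences and kept cuts. It has cost at most $8\delta$. Let $F'$ be the union of $F$ with all loops that meet $F$. Choose $d\ge1$ such that the union of all loops of diameter greater than $d$ has cost at most $\varepsilon/4$. This choice depends only on $\varepsilon$ and the law of $x$. All other parts of $F'$ lie within distance $d$ of $F$. Hence $F'$ has cost at most $\varepsilon/4+O(d^2\delta)$, with an absolute implied constant. We choose $\delta$ so that this is at most $\varepsilon/2$.

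Let $Z$ consist of $[F']$, all vertices in strips that are not good, and all vertices in pieces with more than $w$ vertices. Its density is at most $\varepsilon$. Take the family of good strips. Then (ii)--(iv) hold by construction. For (i), note that lines chosen as fences are frozen. If a strip is not good, then a triangle crossed by one of its lines either meets a fence or lies in the strip, so these lines are frozen too.
\end{proof}

\subsection{The Width of the Pattern}

For a coloring $x$, define
\[
\kappa_L(x)\coloneqq\min_{Z\subseteq Q_L\cap\ZZ^2}\Bigl(|Z|+\dl\bigl(\pi_L|_{\Sigma_L[x,Z]}\bigr)\Bigr).
\]
This quantity depends only on the colors in $Q_L$. We first bound it on average.

\begin{lemma}\label{lem:average}
Every stationary coloring $x$ satisfies $\EE\,\kappa_L(x)=o(L^2)$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$, apply Lemma~\ref{lem:strips}, and write $Q=Q_L$. Let $Z_L$ consist of the vertices of $Q$ that lie in $Z$, in $[\partial Q]$, in $[\lambda]$ for a loop $\lambda$ meeting $\partial Q$, or in a piece meeting $\partial Q$. A vertex outside $Z$ at a large distance $d$ from $\partial Q$ belongs to $Z_L$ only if it is next to a loop, or inside a piece, of diameter at least $d-2$. The probability of this event tends to $0$ as $d\to\infty$. Hence
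\begin{equation}\label{eq:ZL}
\EE|Z_L|\le\varepsilon L^2+o(L^2).
\end{equation}

Now fix an outcome of $x$ and of the decomposition. Call the vertices of $Q$ outside $Z_L$ \emph{free}, and let $y$ range over the colorings of $\ZZ^2$ that differ from $x$ only at free vertices. The frozen interfaces of $x$, and its loops that meet $\partial Q$, are interfaces of every such $y$.

Let $P$ be a piece of a strip $S$. Its \emph{gates} are the $2\rho(S)$ points where the lines of $S$ cross its two cuts. By (iii), the interfaces of $x$ and $y$ coincide near $\partial P$. Moreover, every point of $\partial P$ that lies on an interface is a gate or lies on a frozen interface that passes through no gate of $P$. So an interface of $y$ that enters $P$ at a gate next meets $\partial P$ at another gate. These arcs of $y$ define a $(\rho(S),\rho(S))$-diagram $d_P(y)$. The arcs depend only on the free vertices in $P$, because a triangle that meets $P$ either meets $\partial P$ or lies inside $P$.

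Call $P$ \emph{inner} if the arcs in which the lines of $S$ traverse $P$ all lie in the interior of $Q$. A piece with a free vertex does not meet $\partial Q$, so it lies in the interior of $Q$ and is inner. In every other piece, the arcs of $y$ between gates are those of $x$. In particular, the arcs of $y$ between gates of an inner piece always avoid $\partial Q$.

A \emph{run} is a maximal sequence of consecutive inner pieces of one strip. Runs are finite, since lines are proper curves. The piece that follows a run has the gates of one of its cuts in the interior of $Q$, but it is not inner. So one of its arcs meets $\partial Q$. Lines cross $\partial Q$ in at most $4L$ points, and each such point lies on arcs of at most two pieces. There are therefore at most $8L$ runs.

\begin{claim}
The pattern $\pi_L(y)$ is determined by the products of the diagrams $d_P(y)$ along the runs.
\end{claim}
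\begin{proof}
The colors on $\partial Q$ do not depend on $y$. Start at the midpoint of a bichromatic edge of $\partial Q$ and follow the interface of $y$ into $Q$. If the interface of $x$ through this point is a loop or is frozen, then the route does not depend on $y$. Otherwise, by (i), the point lies on a line of a strip, and the route moves through the pieces of this strip from gate to gate. In pieces that are not inner, it follows arcs that do not depend on $y$. Whenever it enters a run, it avoids $\partial Q$ until it leaves the run again, and the gate at which it leaves is given by the product along the run.
\end{proof}

Consider a run with $m$ free vertices. By (iv), we can group its pieces into at most $m/w+1$ consecutive blocks with at most $2w$ free vertices each. Regard the product along each block as one letter. By (ii), Lemma~\ref{lem:product} and Lemma~\ref{lem:dl}(c), the product along the run, as a function of $y$, has width at most
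\[
2w\bigl(\varepsilon(m/w+1)+C(K,\varepsilon)\bigr)=2\varepsilon m+2w\bigl(\varepsilon+C(K,\varepsilon)\bigr).
\]
Different runs have no free vertices in common. By the claim and Lemma~\ref{lem:dl}(b),
\[
\kappa_L(x)\le|Z_L|+2\varepsilon(L+1)^2+16Lw\bigl(\varepsilon+C(K,\varepsilon)\bigr).
\]
As $K$ and $w$ do not depend on $L$, inequality~\eqref{eq:ZL} gives $\limsup_L\EE\,\kappa_L(x)/L^2\le3\varepsilon$.
\end{proof}

It remains to pass from stationary colorings to the worst case.

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
Suppose that $\dl(\pi_n)>cn^2$ for some $c>0$ and infinitely many $n$. By Lemma~\ref{lem:dl}(d), for each such $n$ there is a coloring $x_n$ with $\kappa_n(x_n)>cn^2$. Extend $x_n$ to $\ZZ^2$ by white vertices, and write $x_n^u(v)\coloneqq x_n(u+v)$ for its translates.

Fix $L$, tile the plane periodically with translates of $Q_L$, and keep the tiles contained in $Q_n$. The pattern of $Q_n$ is determined by the patterns of these tiles and by the colors of the $O(Ln)$ vertices of the remaining triangles. Fix these vertices, together with an optimal set $Z$ in each tile. By Lemma~\ref{lem:dl}(a)--(c), the value $\kappa_n(x_n)$ is at most the sum of $\kappa_L$ over the tiles, plus $O(Ln)$. Averaging over the $L^2$ offsets of the tiling yields
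\begin{equation}\label{eq:subadd}
cn^2\le\frac1{L^2}\sum_{u\in\{0,\dots,n-1\}^2}\kappa_L(x_n^u)+O(Ln).
\end{equation}

Let $\mu_n$ be the law of $x_n^u$ for a uniformly random $u\in\{0,\dots,n-1\}^2$. The space of colorings of $\ZZ^2$ is compact, so a subsequence of the $\mu_n$ converges weakly to a law $\mu$. A unit translation changes $\mu_n$ by $O(1/n)$ in total variation, so $\mu$ is stationary. Since $\kappa_L$ depends on finitely many vertices, \eqref{eq:subadd} implies $\EE_\mu\kappa_L\ge cL^2$ for every $L$. This contradicts Lemma~\ref{lem:average}.
\end{proof}

\subsection{From Patterns to Connectedness}

\begin{corollary}[Theorem~\ref{thm:upper} and the upper bound of Theorem~\ref{thm:path}]
Both $\conn$ on the $n\times n$ retina and $\textsc{Path}_n$ have width $o(n^2)$, and hence order $o(n^2)$.
\end{corollary}

\begin{proof}
Given a subgraph $G$ of the square grid, color $2v$ black for every vertex $v$ of $G$, color $u+v$ black for every edge $uv$ of $G$, and color all other vertices of the triangulation white. A diagonal edge with two black ends joins the midpoints of two edges of $G$ that share a vertex. So the black components of this coloring correspond to the components of $G$. In particular, $\textsc{Path}_n$ is determined by the pattern $\pi_{2n}$ of a coloring in which each color depends on at most one variable. Its width is $o(n^2)$ by Theorem~\ref{thm:pattern} and Lemma~\ref{lem:dl}.

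For a figure $X$, let $G$ be the subgraph induced by $X$. Now each color depends on at most two pixels. Fix $L$, let $m\coloneqq\lceil(n+1)/L\rceil$, and divide $Q_{2mL}$ into $m^2$ tiles of side length $2L$. Let $D$ be a non-empty set of figures in the retina. We distinguish two cases.
\begin{itemize}
\item Suppose that the coloring of some $X\in D$ has a black component in the interior of a tile. Fix the at most $(L+1)^2$ pixels of this tile according to $X$. If some remaining figure has a black pixel outside the tile, then fix this pixel to be black, after which all remaining figures are disconnected. Otherwise, only one figure remains.
\item Otherwise, for every figure in $D$, each black component meets the boundary of a tile. On $D$, connectedness is then determined by the patterns of the tiles. By Lemma~\ref{lem:dl}(a)--(c), it can be made constant by fixing at most $2m^2\dl(\pi_{2L})$ pixels.
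\end{itemize}
Thus the width of connectedness, divided by $n^2$, has limit superior at most $2\dl(\pi_{2L})/L^2$. By Theorem~\ref{thm:pattern}, this tends to $0$ as $L\to\infty$. The bounds on the order follow from Lemma~\ref{lem:dl}(e).
\end{proof}

\section{Conclusion}

On a square retina with $N$ pixels, the order of connectedness lies between $\Omega(N/\log^2N)$ and $o(N)$. The square retina thus behaves differently from the thin torus, where the order is linear. By Fact~\ref{fact:parity}, the upper bound also shows that some unbounded loss in Theorem~\ref{thm:switch} is unavoidable: parity on $\Omega(N)$ variables is not a projection of planar connectedness.

Two questions remain. The first is the exact rate. Is the order $O(N/\log^cN)$ for some $c>0$? A proof would have to replace the compactness argument by a quantitative one. The second concerns bounded error. Narrow decision lists do not by themselves give quantum algorithms, and we do not know whether $\textsc{Path}_n$ can be solved with $o(n^2)$ quantum queries.

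\end{document}
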